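\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\SC}{\mathrm{SC}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
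\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[An integral Shimura-Shintani correspondence]
{An integral Shimura-Shintani correspondence for orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, at arbitrary level $N$, the integral structure of the geometric theta correspondence between elliptic modular forms and the arithmetic quotients of $\SO(r+q,q)$ for $r\geq\max(7,q+2)$. Away from $N$ and an explicit set of small primes, the special cycles of codimension $q$ span a saturated lattice in the cohomology of the congruence tower, taken modulo torsion and the Euler class. This lattice is dual to a module of integral cusp forms. In particular, on a non-compact congruence hyperbolic manifold of dimension at least $8$, every integral class in $H^1$ is virtually a $\Z[1/6N]$-linear combination of totally geodesic hypersurfaces.
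\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}

Shimura \cite{Shimura} attached forms of integral weight to cusp forms of half-integral weight, and Shintani \cite{Shintani} found a map in the other direction whose Fourier coefficients are periods over geodesics. Kudla and Millson \cite{KM} recognised Shintani's map as the case $\SO(2,1)$ of a lift that exists in every signature. It sends a cycle in an arithmetic quotient to the generating series of its intersection numbers with the special cycles. Local coefficients were added in \cite{FM}. Linear relations among special cycles are produced by singular theta lifts \cite{Bo98,BF}. In signature $(2,1)$, Crawford and Funke \cite{CF} constructed such a lift with values in locally harmonic Maass forms, and their equation of currents contains both the Shimura and the Shintani lift.

With rational coefficients the correspondence is well understood once the dimension is large. Special cycles span the relevant cohomology \cite{BMM,BLMM}, and injectivity theorems such as that of \cite{Br} determine the relations among them for suitable lattices.

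Both sides also carry an integral structure, and the lift takes integral cycles to forms with integral coefficients. The basic arithmetic question is whether it identifies the two structures. In other words, does the correspondence survive reduction modulo a given prime $p$? For $\SO(2,1)$ this is tied to Kolyvagin's question on the indivisibility of twisted central $L$-values, see \cite{OS,Pr}. Proofs of injectivity by inner product formulas do not answer it, because they lose the primes dividing certain $L$-values, and these primes are not controlled as the level grows. The $p$-integrality of geometric theta lifts is studied in \cite{Be}. Examples of theta lifts known not to degenerate modulo $p$ are Emerton's integral solution of the basis problem in weight $2$ and prime level \cite{Em} and the Yoshida lifts of \cite{HN}.

In this paper we answer the question in signature $(r+q,q)$ with $r\geq\max(7,q+2)$. The level is arbitrary, the bound on the dimension does not depend on the level, and we make no assumption on $L$-values or on residual Galois representations.

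We detect special cycles by means of tori at the cusps. Over $\Q$ this idea goes back to Bruinier and Freitag \cite{BFr}, see also \cite{FM-res}. Huang, Li, M\"uller and Ye \cite{HLMY} combined it with M\"uller's solution of the basis problem \cite{Mu} to compute Picard groups of Baily-Borel compactifications. We need two new ingredients. The first is a solution of the basis problem modulo $p$ at all levels prime to $p$. The second is a theorem on the local theta lift modulo $p$ which remains valid when $p$ divides the pro-orders of the groups involved. (For the modular local theta correspondence in general, see \cite{Tr}.)

\subsection{Statement of Results}

Throughout, $(V,Q)$ is a rational quadratic space of signature $(r+q,q)$ with
\[
q\geq1,\qquad r\geq\max(7,q+2).
\]
We fix an even lattice $L\subset V$ with dual $L'$ and put $D_L=|L'/L|$. For $N\geq1$ let $\Gamma_N$ be the group of elements of $\Spin(V)(\Q)$ which preserve $L$ and act trivially on $L'/L$ and on $L/NL$. We say that $L$ is \emph{split at} $\ell$ if $L\otimes\Z_\ell$ has the sum of two unimodular hyperbolic planes as an orthogonal summand. This holds for all $\ell\nmid D_L$.

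A vector $x\in V$ of positive length defines a totally geodesic subspace $D_x$ of codimension $q$ in the symmetric space $D$ of $V$, and hence a special cycle $Z(x)$ in each arithmetic quotient of $D$. For $q=1$ the space $D$ is hyperbolic space of dimension $n=r+1$, and the $Z(x)$ are totally geodesic hypersurfaces. We state this case first.

\begin{theorem}[Theorem \ref{generation}]\label{intro hyperbolic}
Let $V$ have signature $(n,1)$ with $n\geq8$, and let $N$ be a multiple of $D_L$. Every class in $H^1(\Gamma_N,\Z)$ becomes, on $\Gamma_{N^a}$ for some $a\geq1$, a $\Z[1/6N]$-linear combination of the classes $Z(x)$. Moreover, $H_1(\Gamma_N,\Z[1/6N])$ is generated modulo torsion by unipotent elements.
\end{theorem}

For split lattices no cover is needed, and the analogue of the Shintani lift is an isomorphism. Let $Z(m,\mu)$ be the special cycle given by the vectors $x\in\mu+L$ with $Q(x)=m$. Let $S_{\kappa,\rho_L}(R)$ be the module of cusp forms of weight $\kappa$ for the Weil representation $\rho_L$ with Fourier coefficients in $R$.

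\begin{theorem}[Theorem \ref{isomorphism}]
Let $V$ have signature $(n,1)$ with $n\geq8$, let $L$ be split at every prime, and put $R=\Z[1/6D_L]$. Then
\[
C\longmapsto\sum_{\mu\in L'/L}\sum_{m>0}\langle C,Z(m,\mu)\rangle\,e(m\tau)\,\mathfrak e_\mu
\]
is an isomorphism from $H_1(\Gamma_1,R)/\mathrm{torsion}$ onto $S_{(n+1)/2,\rho_L}(R)$.
\end{theorem}

Both statements come from our main result, which allows any $q$ and coefficients in the dual of the harmonic polynomials of degree $\lambda\geq0$. Let $H$ be the direct limit over $a$ of the degree $q$ cohomology of $\Gamma_{N^a}$ with these coefficients. We take it $p$-integrally, and modulo torsion and rational multiples of the Euler class. Let $\SC\subset H$ be the span of the special cycles.

\begin{theorem}[Theorem \ref{main}]
Suppose that $L$ is split at all $\ell\nmid N$. Let $p\nmid6ND_L$ be a prime with $p\geq q+\lambda+3$. Then $H/\SC$ is torsion free. The theta lift identifies the dual of $\SC$ with the module of equivariant maps from $p$-integral Schwartz functions to $p$-integral cusp forms of weight $r/2+q+\lambda$.
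\end{theorem}

For $q=2$ this gives an integral form of the generation theorem of \cite{BLMM} for Heegner divisors at arbitrary level, see Theorem \ref{generation}. The global input is the following solution of the basis problem.

\begin{theorem}[Theorem \ref{basis}]
Let $W$ be a positive definite rational quadratic space of dimension $r\geq7$ which has a lattice unimodular at $p$, and let $1\leq j\leq p-3$. Modulo $p$, every $p$-integral cusp form of weight $r/2+j$ and level prime to $p$ is a linear combination of theta series of $W$, of level prime to $p$, with harmonic polynomials of degree $j$.
\end{theorem}

\begin{remark}
The method needs cusps and $r\geq7$. It therefore does not reach compact quotients, nor the case $\SO(2,1)$ itself. We also prove nothing about the torsion in cohomology or about the primes dividing the level.
\end{remark}

In Section \ref{sec basis} we solve the basis problem. We start with quaternary theta series, which we control by the reduction of modular curves at $3$, and then multiply by unary theta series. In Section \ref{sec lift} we deduce that the theta lift is injective modulo $p$. Section \ref{sec cycles} expresses our theta series as intersection numbers, and Section \ref{sec main} contains the proofs of the first three theorems.

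\section{Preliminaries}

Let $p\geq5$ be a prime, $\F$ an algebraic closure of $\F_p$, and $\OO$ the ring of Witt vectors of $\F$. We fix an embedding $\OO\subset\mathbb C$. Let $S$ be a finite set of primes with $2,3\in S$ and $p\notin S$, and put $\Q_S=\prod_{\ell\in S}\Q_\ell$ and $\Z_S=\prod_{\ell\in S}\Z_\ell$. An \emph{$S$-number} is a positive integer with all its prime factors in $S$. Every algebraic group over $\Q_S$ has an open subgroup of pro-order prime to $p$, and so has Haar measures with values in $\OO$ and in $\F$.

\subsection{Modular Forms Modulo $p$}

For an $S$-number $M$ divisible by $4$, let $X(M)$ be the modular curve of full level $M$ over $\OO$, and let $\fc$ be its divisor of cusps. The curve is smooth and proper with geometrically connected fibres \cite{KaMa}. The series $\vartheta=\sum_{n\in\Z}e(n^2\tau)$ is an eta quotient. Its divisor is supported on the cusps, and its leading coefficient at each cusp is a unit of $\OO$. For $\kappa\in\frac12\Z$ we put
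\[
\omega^\kappa=\vartheta^{2\kappa}\,\mathcal O_{X(M)}(2\kappa\operatorname{div}\vartheta).
\]
The group $\Mp_2(\Z)$ acts on this line bundle. By the $q$-expansion principle, its sections are the modular forms of weight $\kappa$ for $\Gamma(M)$ with coefficients in $\OO$. As $\omega^2(-\fc)$ has the degree of the canonical bundle, we have
\begin{equation}\label{vanishing}
H^1\bigl(X(M)_\F,\omega^\kappa(\fb-\fc)\bigr)=0\qquad\text{for $\kappa>2$ and every divisor $\fb\geq0$.}
\end{equation}

Let $\kappa>2$. We write $\cA_\kappa(\OO)$ for the union over $M$ of the modules of cusp forms with coefficients in $\OO$, and we put $\cA_\kappa=\cA_\kappa(\OO)/p$. By \eqref{vanishing},
\[
\cA_\kappa=\bigcup_M H^0\bigl(X(M)_\F,\omega^\kappa(-\fc)\bigr).
\]
The coefficient of $e(m\tau)$ in $f$ is denoted by $a_m(f)$. The slash operators attached to $\GL_2^+(\Z[1/S])$ preserve $\cA_\kappa(\OO)$. The action of $\Mp_2(\Z[1/S])$ extends by continuity to a smooth admissible action of the double cover $G'=\Mp_2(\Q_S)$. We write $\cA_\kappa^\vee$ for the smooth dual of $\cA_\kappa$.

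We call a smooth representation over $\F$ \emph{locally projective} if its restriction to every compact open subgroup $C$ is projective. This means that it is a direct summand of a sum of modules $\F[C/U]$, with $U$ open, normal and of pro-order prime to $p$. The property is preserved by tensor products with arbitrary smooth representations and by smooth duals of admissible representations. It is also preserved by cokernels of injections, since projective modules for a finite group are injective.

\begin{lemma}\label{projective}
For $\kappa>2$ the representations $\cA_\kappa$ and $\cA_\kappa^\vee$ are locally projective.
\end{lemma}

\begin{proof}
Every compact subgroup of $G'$ can be conjugated into $\Mp_2(\Z_S)$ by $\GL_2^+(\Z[1/S])$. So it suffices to show that $H^0=H^0(X(M)_\F,\omega^\kappa(-\fc))$ is free over a Sylow $p$-subgroup $P$ of the double cover of $\SL_2(\Z/M\Z)$. Stabilisers of points of $X(M)_\F$ have order prime to $p$, so $P$ acts freely. By \eqref{vanishing} and the Hochschild-Serre spectral sequence, $H^i(P,H^0)$ is the $i$-th cohomology group of a line bundle on the curve $X(M)_\F/P$. It vanishes for $i\geq2$, and hence $H^0$ is free.
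\end{proof}

\subsection{The Weil Representation}\label{weil}

Let $W$ be a rational quadratic space with a lattice $L_W$ that is even unimodular outside $S$. We write $\cS(W,\OO)$ for the locally constant, compactly supported functions $W\otimes\Q_S\to\OO$, and put $\cS(W)=\cS(W,\OO)/p$. The Weil representation of $G'$, formed with the standard additive character $\psi$, preserves $\cS(W,\OO)$.

Suppose that $W$ is positive definite of dimension $r$, and let $P$ be a harmonic polynomial of degree $j\geq1$ on $L_W\otimes\Z_p$. If $r/2+j>2$, then
\[
\theta(\varphi,P)=\sum_{x\in L_W[1/S]}\varphi(x)P(x)\,e(Q(x)\tau)
\]
defines a $G'$-map $\cS(W,\OO)\to\cA_{r/2+j}(\OO)$. An isotropic vector $u\in L_W/p$ lifts to an isotropic vector of $L_W\otimes\Z_p$, so $P_u=(\,\cdot\,,u)^j$ is the reduction of a harmonic polynomial. We obtain maps $\theta(\,\cdot\,,P_u):\cS(W)\to\cA_{r/2+j}$.

We return to $V$ and put $G=\Spin(V)$. For $\ell\in S$ let $\cS_\ell$ be the factor of $\cS(V)$ at $\ell$. We write $V\otimes\Q_\ell$ as the sum of two hyperbolic planes and a space $V_0$. If $L$ is split at $\ell$, we use a splitting of $L\otimes\Z_\ell$. A partial Fourier transform gives the mixed model (see \cite{Ku})
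\[
\cS_\ell\cong C_c^\infty\bigl(M_2(\Q_\ell),\cS(V_0)\bigr),\qquad
(g\varphi)(x)=g\bigl(\varphi(xg)\bigr)\quad\text{for }g\in\Mp_2(\Q_\ell).
\]
The stabiliser $\mathcal P_\ell\subset G(\Q_\ell)$ of the corresponding isotropic plane acts as follows.
\begin{enumerate}
\item The centre $Z_\ell\cong\Q_\ell$ of the unipotent radical acts by multiplication by $\psi(t\det x)$.
\item The unipotent radical acts on each value $\varphi(x)$ through the Heisenberg group of $V_0\otimes\Q_\ell^2$. For invertible $x$ it maps onto this group.
\item The Levi factor acts through $\GL_2\times\SO(V_0)$. Here $a\in\GL_2$ acts by $x\mapsto a^{-1}x$ and a power of $|\det a|$, and $\SO(V_0)$ acts naturally on $\cS(V_0)$.
\end{enumerate}
Let $\cS_\ell^\reg$ be the subspace of functions supported on $\GL_2(\Q_\ell)$. By (1) it is spanned by the $z\varphi-\varphi$ with $z\in Z_\ell$ and $\varphi\in\cS_\ell$. We also recall that $G(\Q_\ell)$ is generated by the conjugates of $Z_\ell$.

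\section{The Basis Problem Modulo $p$}\label{sec basis}

In this section and the next we fix $j$ with $1\leq j\leq p-3$.

For $d\geq2$ let $H_d\subset\SL_2(\Z_3)$ be the principal congruence subgroup of level $3^d$. It is a pro-$3$ group and so lifts uniquely to $G'$. We call a character of $H_d/H_{d+1}$ \emph{elliptic} if it is non-trivial on the intersection of $H_d$ with every $\GL_2(\Z_3)$-conjugate of the upper unipotent group. We write $\cA_\kappa(\chi)$ for the $\chi$-eigenspace of $H_d$ in $\cA_\kappa$.

\subsection{Quaternary Theta Series}

Let $B$ be the quaternion algebra ramified at $3$ and $\infty$, with its norm form, and let $O_B$ be a maximal order. There is a unique supersingular elliptic curve $E_0$ over $\overline\F_3$, and its endomorphism ring is $O_B$.

We will use the following case of Faltings' comparison theorem, see \cite{FJ} and \cite[Section~1]{DFG}. Let $Y$ be a fine modular curve of level prime to $p$, with universal elliptic curve $\pi$, and let $k=j+2<p$. Then the image of $H^1_c(Y_{\overline\Q},\Sym^jR^1\pi_*\Z_p)$ in $H^1$ corresponds, under the fully faithful functor of Fontaine and Laffaille, to a filtered module whose last step is the module $S_k(Y,\Z_p)$ of cusp forms. This correspondence is compatible with Hecke operators prime to $p$ and with changes of level structure.

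\begin{proposition}\label{quaternary}
If $\chi$ is elliptic, then $\cA_{j+2}(\chi)$ is contained in the span of the $\theta(\varphi,P_u)$ with $\varphi\in\cS(B)$ and $u\in O_B/p$ isotropic.
\end{proposition}

\begin{proof}
Put $k=j+2$. Every $S$-number $M$ is the norm of some $\beta\in O_B$. The substitution $x\mapsto\beta x$ shows that the span in question is stable under $\tau\mapsto M^{\pm1}\tau$.

A form $f\in\cA_k(\chi)$ has level $3^{d+1}M$ for some $S$-number $M$ with $4\mid M$ and $3\nmid M$. We replace $f$ by $f(M\tau)$. This is a form on $\Gamma(3^{d+1})\cap\Gamma_1(M^2)$, again with an elliptic character.

Let $Y_1$ be the curve classifying elliptic curves $E$ with a point $P$ of order $M^2$, and let $Y\to Y_1$ classify bases of $E[3^{d+1}]$. Let $\varepsilon\in\Z[1/3][H_d/H_{d+1}]$ be the sum of the idempotents of the elliptic characters. It commutes with $\GL_2(\Z/3^{d+1}\Z)$ and with the Hecke operators $T_m$ for $3\nmid m$. The curve of $\Gamma_0(3^{2d+2})\cap\Gamma_1(3^{d+1}M^2)$ is a quotient of $Y$. Pulling back $f^*(\tau)=f(3^{d+1}\tau)$ from it extends $f$ to an element of $\varepsilon S_k(Y,\F)$, and $a_1(T_mf^*)=a_m(f^*)$.

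\emph{Step 1.} Put $\cL=\Sym^jR^1\pi_*\F_p$. Let $t=\sum c_mT_m$, with $c_m\in\Z$ and $(m,3p)=1$, and suppose that $t$ kills $\varepsilon H^1_c(Y_{\overline\Q},\cL)$. Then $t\varepsilon$ maps $H^1_c(Y_{\overline\Q},\Sym^jR^1\pi_*\Z_p)$ into $p$ times itself. By the comparison theorem $t\varepsilon$ is divisible by $p$ on $S_k(Y,\Z_p)$. Hence
\begin{equation}\label{relation}
\sum c_m\,a_m(f^*)=0.
\end{equation}

\emph{Step 2.} We compute $\varepsilon H^1_c$ by reduction at $3$, following the method of Deligne and Carayol \cite{Ca}. Each geometric component of $Y$ has a model over $\Z_3[\zeta_{3^{d+1}}]$ which is finite over $Y_1$. Its compactification is smooth outside the supersingular points, and the cusps are \'etale over the base. The stabiliser in $\SL_2(\Z/3^{d+1}\Z)$ of an ordinary point of the special fibre contains a conjugate of the upper unipotent group. For these facts see \cite[10.9 and 13.7]{KaMa}.

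Let $\mathcal R$ be the direct image on $Y_1\otimes\overline\F_3$ of the nearby cycles of $\F_p$. Since $\cL$ is tame along the cusps, \cite[Exp.~XIII, 2.1.11]{SGA} gives
\[
H^1_c(Y_{\overline\Q},\cL)=H^1_c(Y_1\otimes\overline\F_3,\mathcal R\otimes\cL).
\]
The stalk of $\mathcal R$ at an ordinary point is the permutation module on the points above it. By the definition of an elliptic character, $\varepsilon$ kills this module.

At a supersingular point $y=(E_0,P_y)$, the Serre-Tate theorem shows that the stalk depends only on the formal group of $E_0$, and functorially so. Let $\Psi$ be the $\varepsilon$-part of its first cohomology group. This is a finite $\F_p$-module with an action of $(O_B\otimes\Z_3)^\times$. The action is smooth, because all subgroups of finite index in this group are open. We obtain
\[
\varepsilon H^1_c(Y_{\overline\Q},\cL)=\bigoplus_y\Psi\otimes\Sym^jH^1(E_0,\F_p).
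\]
The pairs $(E_0,P_y)$ have no automorphisms. So for $(m,3p)=1$ the $(y,y')$-block of $T_m$ is
\[
\sum_{\substack{\alpha\in O_B,\ Q(\alpha)=m\\ \alpha P_y=P_{y'}}}\alpha^*\otimes\Sym^j\alpha^*.
\]
The condition $\alpha P_y=P_{y'}$ and the matrix coefficients of $\Psi$ are locally constant in $\alpha\in O_B\otimes\Z_S$. Since $j<p$, the matrix coefficients of $\Sym^j$ on $O_B/p\cong M_2(\F_p)$ are linear combinations of the $P_u$ with $u$ of rank one. Hence there are finitely many forms $\theta_i$ in our span, with coefficients in $\F_p$, such that the $a_m(\theta_i)$ are the matrix entries of $T_m$ for $(m,3p)=1$. We may take $a_m(\theta_i)=0$ for $3\mid m$.

\emph{Step 3.} By \eqref{relation}, every linear relation among the $a_m$ with $(m,3p)=1$ that holds for all $\theta_i$ also holds for $f^*$. So there is a linear combination $\theta$ of the $\theta_i$ with $a_m(\theta)=a_m(f^*)$ for $(m,3p)=1$. For $3\mid m$ we have $a_m(f^*)=0$, because the character of $f$ is non-trivial on the upper unipotent matrices. Thus $f^*-\theta$ is a cusp form of weight $k<p$ whose coefficients are supported on the multiples of $p$. Such a form vanishes by Katz's theorem on the kernel of the theta operator \cite{Ka}.
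\end{proof}

\subsection{Multiplication by Unary Theta Series}

Consider the line with quadratic form $ax^2$, where $a\in\Z[1/S]^\times$ is positive and $v_3(a)\in\{0,1\}$. Let $x_0\in\Z[1/3]$ either be $0$ or satisfy $v_3(ax_0^2)=-d-1$, and put $\alpha=ax_0^2$. The characteristic function of $x_0+\Z_3$ is an eigenvector of $H_d$ with character
\begin{equation}\label{character}
\begin{psmallmatrix}*&b\\c&*\end{psmallmatrix}\longmapsto\psi(b\alpha).
\end{equation}
For the upper unipotent and diagonal elements this is immediate. The lower unipotent elements act trivially because the Fourier transform is supported on $a^{-1}\Z_3$. The Fourier transform itself is therefore an eigenvector with character $\psi(-c\alpha)$.

Let $\varphi_3$ be one of these two eigenvectors, and let $\chi'$ be its character. Let $\mathcal U$ be the space of unary theta series $\theta(\varphi_3\otimes\varphi',1)$ modulo $p$, with $\varphi'$ arbitrary at the primes of $S\smallsetminus\{3\}$. The next lemma is a version of Castelnuovo's pencil trick (see \cite{Mum}). The possible base points at the cusps are overcome by raising the level at $2$.

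\begin{lemma}\label{pencil}
For $\kappa\geq3$ and any character $\chi$ of $H_d/H_{d+1}$, the products of elements of $\cA_\kappa(\chi)$ and $\mathcal U$ span $\cA_{\kappa+1/2}(\chi\chi')$.
\end{lemma}

\begin{proof}
By the Jacobi triple product, $\sum_{x\in x_0+\Z}e(ax^2\tau)$ has no zeros in the upper half plane. It is non-zero modulo $p$, so its divisor on $X(M)$ is horizontal and supported on the cusps. This form, or a translate of it under $\Mp_2(\Z_3)$, lies in $\mathcal U$. Hence $\mathcal U$ has no base points outside the cusps.

For $\gamma\in\Mp_2(\Z_S)$ let $\operatorname{ord}_\gamma f$ be the least $m$ with $a_m(\gamma f)\neq0$. Let $F\in\cA_{\kappa+1/2}(\chi\chi')$, and choose $\delta>0$ with $\operatorname{ord}_\gamma F\geq\delta$ for all $\gamma$.

Fix $\gamma$. As $\Z[1/6]$ is dense in $\R\times\Q_3$, there is an $x\neq0$ in $\Z[1/6]$ with $ax^2<\delta$ and $(\gamma_3\varphi_3)(x)\neq0$. Choose $\varphi'$ so that $\gamma\varphi'$ is $1$ at $x$ and $0$ at $-x$. This gives $\theta\in\mathcal U$ with $\operatorname{ord}_\gamma\theta<\delta$. By compactness, finitely many $\theta$ suffice for all $\gamma$.

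So some finite-dimensional subspace of $\mathcal U$ has a base divisor $\fb$ which is supported on the cusps and has order less than $\delta$ at each of them. Two general members $\theta_1,\theta_2$ of this subspace have $\fb$ as their common divisor. On $X(M)_\F$, for $M$ sufficiently divisible, they give an exact sequence
\[
0\to\omega^{\kappa-1/2}(\fb-\fc)\to\omega^\kappa(-\fc)^{\oplus2}\to\omega^{\kappa+1/2}(-\fb-\fc)\to0.
\]
The form $F$ is a section of the last term. By \eqref{vanishing} we have $F=\theta_1f_1+\theta_2f_2$ with $f_1,f_2\in\cA_\kappa$. Finally we project $f_1$ and $f_2$ to $\cA_\kappa(\chi)$.
\end{proof}

\begin{theorem}\label{basis}
Let $W$ be positive definite of dimension $r\geq7$, and let $L_W\subset W$ be a lattice which is unimodular at $p$. For all sufficiently large $S$, the space $\cA_{r/2+j}$ is spanned by the $\theta(\varphi,P_u)$ with $\varphi\in\cS(W)$ and $u\in L_W/p$ isotropic.
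\end{theorem}

\begin{proof}
By the Hasse-Minkowski theorem $W=B\oplus W_1$, with $\dim W_1\geq3$. Since $-1$ is not a square in $\Q_3$, every ternary space over $\Q_3$ contains a plane of determinant $1$. By Witt cancellation, $W_1\otimes\Q_p$ has an orthogonal basis of vectors of unit length. Weak approximation now gives a diagonalisation $W_1=\langle a_1,\dots,a_{r-4}\rangle$ in which the $a_i$ are $p$-adic units, $v_3(a_i)\in\{0,1\}$, and $a_1/a_2$ is a square in $\Z_3^\times$.

The lattice $O_B\oplus\Z^{r-4}$ is unimodular at $p$. After a rational isometry of $W$ we may assume that it agrees with $L_W$ at $p$. We take $S$ so large that the two lattices agree outside $S$.

Let $F\in\cA_{r/2+j}$. Choose $d\geq2$ with $d+1\equiv v_3(a_1)\bmod2$ such that $H_d$ fixes $F$. On the first line we take the eigenvector \eqref{character} with $x_0\neq0$, and on the second line the Fourier transform of such an eigenvector. On the other lines we take $x_0=0$. The product of all the characters is
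\[
\chi'=\psi(b\alpha_1-c\alpha_2),\qquad v_3(\alpha_1)=v_3(\alpha_2)=-d-1,\quad\alpha_1/\alpha_2\in\Z_3^{\times2}.
\]
Let $(u,v)\in\Z_3^2$ be primitive. On $1+t\begin{psmallmatrix}-uv&u^2\\-v^2&uv\end{psmallmatrix}$ the character $\chi'$ takes the value $\psi(t(u^2\alpha_1+v^2\alpha_2))$. As $u^2+v^2$ is anisotropic modulo $3$, the character $\chi'$ is elliptic, and so is its inverse.

Applying Lemma \ref{pencil} once for each line, we write $F$ as a sum of products of a form in $\cA_{j+2}(\chi'^{-1})$ with a theta series of $W_1$. Proposition \ref{quaternary} completes the proof.
\end{proof}

\section{The Theta Lift Modulo $p$}\label{sec lift}

From now on $p\nmid D_L$, and we put $\kappa=r/2+j$ and $\cA=\cA_\kappa$. The space $V$ has Witt index $q$. So for large $S$ we have
\[
L[1/S]=U_1\oplus\dots\oplus U_q\oplus L_W[1/S],
\]
with unimodular hyperbolic planes $U_i$ and a lattice $L_W$ in a positive definite space $W$ of dimension $r$. We take $S$ so large that it contains the prime factors of $D_L$ and that Theorem \ref{basis} applies. The theta lift of $\cA^\vee$ is the representation of $G(\Q_S)$ on the space of coinvariants
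\[
\Theta=\bigl(\cS(V)\otimes\cA^\vee\bigr)_{\SL_2(\Q_S)}.
\]
Its linear dual is $\Hom_{G'}(\cS(V),\cA)$.

\subsection{The Local Lift}

Let $\ell\in T\subset S$. Let $\cN$ be a locally projective representation of $\Mp_2(\Q_T)$ on which the kernel of the covering acts by the same sign as on $\cS_\ell$. We put
\[
\Theta_\ell(\cN)=(\cS_\ell\otimes\cN)_{\SL_2(\Q_\ell)}.
\]
This is a representation of $G(\Q_\ell)\times\Mp_2(\Q_{T\smallsetminus\{\ell\}})$.

\begin{proposition}\label{no invariants}
The representation $\Theta_\ell(\cN)$ is locally projective for $\Mp_2(\Q_{T\smallsetminus\{\ell\}})$, and it has no non-zero vector fixed by $G(\Q_\ell)$.
\end{proposition}

\begin{proof}
Let $C_0$ and $C_1$ be the stabilisers of two adjacent vertices of the tree of $\SL_2(\Q_\ell)$, and put $I=C_0\cap C_1$ and $\mathcal M=\cS_\ell\otimes\cN$. Since $C_0$ and $C_1$ generate the group, we have an exact sequence
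\begin{equation}\label{tree}
\mathcal M_I\xrightarrow{\ \partial\ }\mathcal M_{C_0}\oplus\mathcal M_{C_1}\longrightarrow\Theta_\ell(\cN)\longrightarrow0.
\end{equation}
For $C$ compact open, the functor $X\mapsto(X\otimes\cN)_C$ is a direct summand of a sum of functors $X\mapsto X^U$, with $U$ of pro-order prime to $p$. So this functor is exact, and as a $G(\Q_\ell)$-module $\mathcal M_C$ is a direct summand of a sum of copies of $\cS_\ell$. Using compact subgroups of $\Mp_2(\Q_T)$ in the same way, we see that $\mathcal M_C$ is locally projective at the remaining primes.

Let $A\cong\Z^2$ be the group generated by $\operatorname{diag}(\ell^2,1)$ and $\operatorname{diag}(1,\ell^2)$ in the Levi factor. These elements have trivial spinor norm, so they come from $G(\Q_\ell)$. In the mixed model
\[
\cS_\ell=C_c^\infty(\Q_\ell^2)\otimes C_c^\infty(\Q_\ell^2)\otimes\cS(V_0),
\]
and up to scalars the two generators act as dilations of the first two factors. Now $C_c^\infty(\Q_\ell^2)$ is free over the ring of Laurent polynomials in the dilation by $\ell^2$. A basis consists of the characteristic function of $\Z_\ell^2$, together with a basis of a complement of the constants in the locally constant functions on $\Z_\ell^2\smallsetminus\ell^2\Z_\ell^2$. So $\cS_\ell$ is free over $\F[A]$, and each $\mathcal M_C$ is projective over $\F[A]$. As $A$ has rank two, it follows that
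\begin{equation}\label{depth}
H^0(A,\mathcal M_C)=H^1(A,\mathcal M_C)=0.
\end{equation}

We claim that $\partial$ is injective. As a representation of $\SL_2(\Q_\ell)$, the submodule $\cS_\ell^\reg\otimes\cN$ is a sum of copies of $C_c^\infty(\SL_2(\Q_\ell))$. On each copy, $\partial$ is the boundary map of the tree, which is injective. By exactness, $\partial$ is injective on the subspace $(\cS_\ell^\reg\otimes\cN)_I$ of $\mathcal M_I$. For $v\in\ker\partial$ and $z\in Z_\ell$ the vector $zv-v$ lies in this subspace, and so it vanishes. Thus $Z_\ell$ acts trivially on the $G(\Q_\ell)$-module $\ker\partial$. Therefore $G(\Q_\ell)$ acts trivially on it, and $\ker\partial=0$ by \eqref{depth}.

Hence \eqref{tree} is a short exact sequence. This gives the local projectivity, and \eqref{depth} gives $H^0(A,\Theta_\ell(\cN))=0$.
\end{proof}

Let $K_\ell\subset G(\Q_\ell)$ be the group of elements preserving $L_\ell=L\otimes\Z_\ell$ and acting trivially on $L_\ell'/L_\ell$. Let $\rho_\ell\subset\cS_\ell^{K_\ell}$ be the span of the characteristic functions of the cosets $\mu+L_\ell$ with $\mu\in L'_\ell$.

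\begin{proposition}\label{split}
Suppose that $L$ is split at $\ell$. Then the first of the natural maps
\[
(\rho_\ell\otimes\cN)_{\SL_2(\Z_\ell)}\longrightarrow(\cS_\ell^{K_\ell}\otimes\cN)_{\SL_2(\Q_\ell)}\longrightarrow\Theta_\ell(\cN)
\]
is bijective and the second is injective. In particular the middle term is locally projective.
\end{proposition}

\begin{proof}
By Eichler's criterion (\cite[Proposition~3.3]{GHS}, whose proof is valid over $\Z_\ell$), the $K_\ell$-orbit of a primitive vector of $L'_\ell$ is determined by its length and its class modulo $L_\ell$. So $\cS_\ell^{K_\ell}$ is spanned by the dilates of the functions $h(Q(x))\varphi(x)$, with $\varphi\in\rho_\ell$ and $h$ locally constant. These lie in the span of the translates of $\rho_\ell$ under the Borel subgroup of $\Mp_2(\Q_\ell)$. Hence the first map is onto.

It remains to show that the composite is injective. In the mixed model, the integral
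\[
\varphi\otimes v\longmapsto\int_{\SL_2(\Q_\ell)}g\bigl(\varphi(g)\otimes v\bigr)\,dg\in\cS(V_0)\otimes\cN
\]
factors through $\Theta_\ell(\cN)$. An element of $\rho_\ell$ is the characteristic function of $M_2(\Z_\ell)$ times its value at $1$. So on $(\rho_\ell\otimes\cN)_{\SL_2(\Z_\ell)}$ the integral is the norm map from coinvariants to invariants. For a projective module the norm map is bijective.
\end{proof}

The space $\Theta$ is obtained from $\cA^\vee$ by applying the functors $\Theta_\ell$ for all $\ell\in S$, in any order. Lemma \ref{projective} and the two propositions therefore give the following.

\begin{corollary}\label{global}
For every $\ell\in S$, the space $\Theta$ has no non-zero vector fixed by $G(\Q_\ell)$. If $K$ is the product of the $K_\ell$ over some set of primes in $S$ at which $L$ is split, then $(\cS(V)^K\otimes\cA^\vee)_{\SL_2(\Q_S)}$ embeds in $\Theta$.
\end{corollary}

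\subsection{Injectivity}

Let $e_i\in U_i$ be a primitive isotropic vector. For $y\in W\otimes\Q_S$ we put
\[
\varphi_W(y)=\int_{\Q_S^q}\varphi(y+s_1e_1+\dots+s_qe_q)\,ds,\qquad\operatorname{vol}(\Z_S)=1.
\]
The map $\varphi\mapsto\varphi_W$ is a surjection $\cS(V)\to\cS(W)$, equivariant for $G'$ and for $\Spin(W)$. For isotropic $u\in L_W/p$ we obtain a $G'$-map
\[
\Lambda_u:\cS(V)\to\cA,\qquad\Lambda_u(\varphi)=\theta(\varphi_W,P_u).
\]
Let $\mathcal J$ be the set of all maps $\Lambda_u\circ g$ with $g\in G(\Q_S)$, and put $\cS^\reg=\bigotimes_{\ell\in S}\cS^\reg_\ell$. The next lemma plays the role of Ihara's lemma.

\begin{lemma}\label{ihara}
The spaces $\Lambda(\cS^\reg)$ with $\Lambda\in\mathcal J$ span $\cA$.
\end{lemma}

\begin{proof}
Let $\xi$ be a linear form on $\cA$ which kills all these spaces. The $G(\Q_\ell)$-translates of $\cS_\ell^\reg$ span the space $\cS^0_\ell$ generated by all $g\varphi-\varphi$. Hence every $\xi\circ\Lambda_u$ vanishes on $\bigotimes_\ell\cS_\ell^0$.

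Fix $\ell\in S$ and a function $\varphi'$ at the other primes, and suppose that every $\xi\circ\Lambda_u$ vanishes on $\cS^0_\ell\otimes\varphi'$. We claim that every $\xi\circ\Lambda_u$ vanishes on $\cS_\ell\otimes\varphi'$.

Let $\varphi\in\cS_\ell\otimes\varphi'$ and put $c(u)=\xi(\Lambda_u(\varphi))$. Suppose that $\gamma\in\Spin(W)(\Q)$ preserves $L_W[1/S]$ and fixes $\varphi'$. Then $\gamma\varphi-\varphi\in\cS_\ell^0\otimes\varphi'$, and so
\[
c(u)=\xi(\Lambda_{\gamma u}(\gamma\varphi))=c(\gamma u).
\]
As $W$ is isotropic at $\ell$, strong approximation shows that these $\gamma$ act transitively on the non-zero isotropic vectors of $L_W/p$. So $c(u)=c(au)=a^jc(u)$ for all $a\in\F_p^\times$. Since $p-1\nmid j$, we get $c=0$, which proves the claim.

Applying the claim to one prime after another, we find $\xi\circ\Lambda_u=0$ for all $u$. By Theorem \ref{basis}, $\xi=0$.
\end{proof}

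\begin{theorem}\label{injective}
An element of $\Theta$ which is annihilated by every $\Lambda\in\mathcal J$ is zero.
\end{theorem}

\begin{proof}
We restrict to a parabolic subgroup, as in the theory of representations of low rank of Howe and J.-S.~Li \cite{Li}.

The annihilator of $\mathcal J$ in $\Theta$ is stable under $G(\Q_S)$. Suppose that it contains some $t\neq0$. By Corollary \ref{global}, for any $\ell\in S$ there are $g\in G(\Q_\ell)$ and $z\in Z_\ell$ with $(z-1)gt\neq0$. Making this replacement for each $\ell$ in turn, we may assume that $t$ comes from
\[
\Theta^\reg=(\cS^\reg\otimes\cA^\vee)_{\SL_2(\Q_S)}.
\]
So the annihilator $\mathcal T$ of $\mathcal J$ in $\Theta^\reg$ is non-zero. It is stable under $\mathcal P=\prod_{\ell\in S}\mathcal P_\ell$.

We write $\cS(V_0)$ for the tensor product of the local spaces, and put $x_c=\operatorname{diag}(c,1)$ for $c\in\Q_S^\times$. Sending $\varphi\otimes\xi$ to the function
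\[
c\longmapsto\int_{\SL_2(\Q_S)}g\bigl(\varphi(x_cg)\otimes\xi\bigr)\,dg
\]
identifies $\Theta^\reg$ with $C_c^\infty(\Q_S^\times,\cS(V_0)\otimes\cA^\vee)$.

We now use the formulas (1)--(3) of Section \ref{weil}. By (1), a $\mathcal P$-stable subspace is stable under multiplication by locally constant functions of $c$. It is therefore determined by its spaces of values at the points $c$. The spinor norm on $\SO(V_0)$ is onto, so by (3) the group $\mathcal P$ permutes these points transitively. Hence a $\mathcal P$-stable subspace is determined by its space of values at $c=1$.

By (2), the values of $\mathcal T$ at $1$ form a subspace of $\cS(V_0)\otimes\cA^\vee$ which is stable under the Heisenberg group. This group acts on $\cS(V_0)$ by all translations and all multiplications by characters, so it acts irreducibly and with scalar commutant. The space of values is thus $\cS(V_0)\otimes\mathcal X$ for a non-zero subspace $\mathcal X\subset\cA^\vee$.

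The subgroup $\SL_2(\Q_S)$ of the Levi factor acts on the values at $1$ by the diagonal action on $\cS(V_0)\otimes\cA^\vee$. So $\mathcal X$ is stable under $G'$. It follows that the image of $\cS^\reg\otimes\mathcal X$ in $\Theta^\reg$ is a $\mathcal P$-stable subspace with the same values at $1$ as $\mathcal T$, and hence equals $\mathcal T$. Thus $\mathcal X$ kills $\Lambda(\cS^\reg)$ for all $\Lambda\in\mathcal J$. This contradicts Lemma \ref{ihara}.
\end{proof}

\section{Special Cycles}\label{sec cycles}

\subsection{The Setting}

Let $\lambda\geq0$, and let $N\geq1$ be such that $L$ is split at all $\ell\nmid N$. We assume that $p\nmid6ND_L$ and $p\geq q+\lambda+3$. We apply Section \ref{sec lift} with
\[
j=q+\lambda
\]
and with a set $S$ that contains the prime factors of $N$.

Let $D$ be a connected component of the space of oriented negative $q$-planes in $V\otimes\R$. For $Q(x)>0$, the subspace $D_x$ is the zero locus of the section $z\mapsto(x,\cdot)|_z$ of the dual tautological bundle. This section gives it a co-orientation.

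Let $\mathcal H$ be the $\OO$-span of the polynomials $(\,\cdot\,,u)^\lambda$ with $u\in L\otimes\Z_p$ isotropic. It is a lattice in the space of harmonic polynomials of degree $\lambda$. Evaluation at $x\in L\otimes\Z_{(p)}$ is an element $x^{[\lambda]}$ of the dual lattice $\mathcal H^*$. For $\Gamma=\Gamma_{N^a}$ and $Q(x)>0$, the invariant and locally finite cycle $\sum_{y\in\Gamma x}D_y\otimes y^{[\lambda]}$ defines a class
\[
Z(x)\in H^q(\Gamma,\mathcal H^*).
\]
Let $\mathbf e$ be the Euler class of the tautological bundle if $\lambda=0$, and put $\mathbf e=0$ otherwise. We let $H$ be the image of $\varinjlim_aH^q(\Gamma_{N^a},\mathcal H^*)$ in the quotient of $\varinjlim_aH^q(\Gamma_{N^a},\mathcal H^*[1/p])$ by the span of $\mathbf e$. We let $\SC\subset H$ be the $\OO$-span of the classes $Z(x)$ of all levels $N^a$.

For $a\geq1$ the index of $\Gamma_{N^{a+1}}$ in $\Gamma_{N^a}$ is prime to $p$. By transfer, $H$ is an increasing union of finitely generated saturated submodules. The same then holds for $\SC$, so $\SC$ is a free $\OO$-module.

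Let $\cS_N(\OO)\subset\cS(V,\OO)$ consist of the functions invariant under $K_\ell$ for all $\ell\in S$ with $\ell\nmid N$, and put $\cS_N=\cS_N(\OO)/p$. For $\varphi\in\cS_N(\OO)$ and $m>0$ we define
\[
Z(m,\varphi)=\sum_{x\in L[1/S],\ Q(x)=m}\varphi(x)\,D_x\otimes x^{[\lambda]}\in\SC.
\]

\begin{lemma}\label{span}
The classes $Z(m,\varphi)$ span $\SC$.
\end{lemma}

\begin{proof}
Write $\Gamma_{N^a}=G(\Q)\cap K$ for the obvious compact open subgroup $K$ of the finite adelic group. It suffices to treat $Z(x)$ with $x$ primitive in $L[1/S]$. Put $m=Q(x)$.

As $x^\perp$ is isotropic, $G(\Q)$ acts transitively on the vectors of length $m$. Strong approximation for $\Spin(x^\perp)$ then gives $\Gamma_{N^a}x=V\cap Kx$. By Eichler's criterion at the primes outside $S$, this is the set of primitive $y\in L[1/S]$ with $Q(y)=m$ and $\varphi(y)=1$, for a suitable characteristic function $\varphi\in\cS_N(\OO)$. M\"obius inversion gives
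\[
Z(x)=\sum_d\mu(d)\,d^\lambda\,Z\bigl(m/d^2,\varphi(d\,\cdot)\bigr),
\]
a finite sum over the positive integers $d$ prime to $S$.
\end{proof}

Let $\beta\in\Hom_\OO(\SC,\OO)$. At each finite level, $\beta$ is given by a compact cycle with complex coefficients which pairs to zero with $\mathbf e$. By the theorem of Kudla and Millson \cite{KM}, and by \cite[Theorems~1.1 and 1.2]{FM} for $\lambda>0$, the series
\begin{equation}\label{KM lift}
\Lambda_\beta(\varphi)=\sum_{m>0}\beta(Z(m,\varphi))\,e(m\tau)
\end{equation}
is a cusp form of weight $\kappa=r/2+q+\lambda$, and $\Lambda_\beta:\cS_N(\OO)\to\cA_\kappa(\OO)$ is $G'$-equivariant.

\subsection{Tori at the Cusps}

Let $w_1,\dots,w_q\in L_W$ be non-zero and pairwise orthogonal, and let $\tilde u\in L_W\otimes\Z_p$ be isotropic and orthogonal to all of them. The Eichler transformations
\[
\gamma_i(t):x\longmapsto x+t(x,e_i)w_i-t(x,w_i)e_i-t^2Q(w_i)(x,e_i)e_i
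\]
commute with each other and fix $\tilde u$. If $M$ is a sufficiently divisible $S$-number, the $\gamma_i(M)$ generate a subgroup $\Z^q$ of a given $\Gamma_{N^a}$. Its fundamental class, with coefficient $M^{-q}(\,\cdot\,,\tilde u)^\lambda$, defines a class $C\in H_q(\Gamma_{N^a},\mathcal H)$ which does not depend on $M$.

The same construction applies after conjugation by any $\gamma\in G(\Q)$ that preserves $L[1/S]$. We call the resulting classes \emph{cusp tori}. The following is an integral form of the boundary computations in \cite{BFr,FM-res}.

\begin{proposition}\label{tori}
Every cusp torus defines a linear form $H\to\OO$. For the torus $C$ above we have
\[
\sum_{m>0}\langle C,Z(m,\varphi)\rangle\,e(m\tau)=\pm\,\theta\Bigl(\varphi_W,\ (\,\cdot\,,\tilde u)^\lambda\prod_{i=1}^q(\,\cdot\,,w_i)\Bigr).
\]
This formula holds for every $\varphi\in\cS(V,\OO)$ if the pairing is taken on a group which fixes $\varphi$.
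\end{proposition}

\begin{proof}
Choose a negative vector $v_i\in U_i\otimes\R$ with $(v_i,e_i)=1$. We send $t\in\R^q$ to the plane spanned by the vectors $\gamma_i(Mt_i)v_i$. This $\Z^q$-equivariant map $\R^q\to D$ represents the torus. The given vectors trivialise the tautological bundle along it, so $\langle C,\mathbf e\rangle=0$. This proves the first assertion.

In this trivialisation, the section defining $D_x$ is $(f_1(t_1),\dots,f_q(t_q))$ with
\[
f_i(t)=(x,v_i)+tM(x,w_i)-t^2M^2Q(w_i)(x,e_i).
\]
The intersection number is a sum over the $\Z^q$-orbits of vectors $x$. If some $f_i$ is constant, the section can be deformed to one without zeros, and the orbit contributes nothing. Otherwise the orbit is free, and its multiplicity is the product of the degrees of the proper maps $f_i:\R\to\R$. The degree of $f_i$ is $0$ if $(x,e_i)\neq0$, and is the sign of $(x,w_i)$ if $(x,e_i)=0$.

So only the vectors $x=y+\sum s_ie_i$ with $y\in L_W[1/S]$ and $s_i\in\Z[1/S]$ contribute. On these, $\gamma_i(M)$ shifts $s_i$ by $-M(y,w_i)$. If a Schwartz function $h$ on $\Q_S$ has a period $b\neq0$ in $\Z[1/S]$, then
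\[
\sum_{s\in\Z[1/S]/b\Z}h(s)=|b|\int_{\Q_S}h(s)\,ds.
\]
Applying this to each $s_i$ gives the formula.
\end{proof}

\begin{lemma}\label{congruent}
For every non-zero isotropic $u\in L_W/p$ there are $w_1,\dots,w_q$ and $\tilde u$ as above which are all congruent to $u$ modulo $p$.
\end{lemma}

\begin{proof}
Lift $u$ to an isotropic vector $u_0$ in a unimodular hyperbolic plane of $L_W\otimes\Z_p$. Since $r\geq q+2$, the complement of this plane contains pairwise orthogonal vectors $b_1,\dots,b_q$ of unit length. The vectors $u_0+pb_i$ are anisotropic, pairwise orthogonal, and orthogonal to $u_0$.

By the Gram-Schmidt process we can approximate them $p$-adically by pairwise orthogonal vectors $w_i\in W$. Multiplying by integers congruent to $1$ modulo a high power of $p$, we may assume that $w_i\in L_W$. The vector $u_0$ is a smooth point of the isotropic cone in the non-degenerate space orthogonal to the $u_0+pb_i$. So if the approximation is close enough, there is an isotropic $\tilde u$ near $u_0$ which is orthogonal to the $w_i$.
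\end{proof}

For this choice, the series in Proposition \ref{tori} is congruent to $\pm\Lambda_u(\varphi)$ modulo $p$.

\section{The Integral Correspondence}\label{sec main}

We keep the assumptions of Section \ref{sec cycles} and prove the main result.

\begin{theorem}\label{main}
\begin{enumerate}
\item If $t\in\SC$ pairs with every cusp torus to an element of $p\OO$, then $t\in p\,\SC$. In particular $H/\SC$ is torsion free.
\item The lift $\beta\mapsto\Lambda_\beta$ is an isomorphism
\[
\Hom_\OO(\SC,\OO)\xrightarrow{\ \sim\ }\Hom_{G'}\bigl(\cS_N(\OO),\cA_\kappa(\OO)\bigr).
\]
Every $G'$-map $\cS_N\to\cA$ is the reduction of some $\Lambda_\beta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\Theta_N=(\cS_N\otimes\cA^\vee)_{\SL_2(\Q_S)}$. This space embeds in $\Theta$ by Corollary \ref{global}.

By Lemma \ref{span} we can write any $t\in\SC$ as a finite sum $\sum_mZ(m,\varphi_m)$. Let $U\subset G'$ be an open subgroup of pro-order prime to $p$ which fixes all the $\varphi_m$. Let $a_m^U\in\cA^\vee$ be the composite of $a_m$ with the projection onto the $U$-invariants. The class $\tilde t\in\Theta_N$ of $\sum\varphi_m\otimes a_m^U$ satisfies
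\[
\langle\Lambda,\tilde t\,\rangle=\sum_ma_m(\Lambda(\varphi_m))\qquad\text{for all }\Lambda\in\Hom_{G'}(\cS_N,\cA).
\]

Suppose that $t$ pairs with all cusp tori into $p\OO$. Let $g\in G(\Q_S)$. By strong approximation there is a $\gamma\in G(\Q)$, preserving $L[1/S]$, with $\gamma\varphi_m=g\varphi_m$ for all $m$. Let $C$ be the torus attached to $u$ by Lemma \ref{congruent}. Then Proposition \ref{tori} gives
\[
\langle\Lambda_u\circ g,\tilde t\,\rangle\equiv\pm\langle\gamma^{-1}C,t\rangle\equiv0\pmod p.
\]
So $\tilde t=0$ by Theorem \ref{injective}. For any $\beta$ we can pair $\tilde t$ with the reduction of \eqref{KM lift}, and we find $\beta(t)\in p\OO$. Since $\SC$ is free, $t\in p\,\SC$. This applies in particular to every $t\in\SC\cap pH$, and (1) follows.

For (2), injectivity follows from Lemma \ref{span}. Let $\Lambda:\cS_N\to\cA$ be a $G'$-map. We have just seen that $\tilde t=0$ whenever $t\in p\,\SC$, however $t$ is written as a sum. So $t\mapsto\langle\Lambda,\tilde t\,\rangle$ is a well-defined linear form on $\SC/p$. Any lift $\beta$ of it satisfies $\Lambda_\beta\equiv\Lambda$ modulo $p$.

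Now let $\Lambda$ be a $G'$-map $\cS_N(\OO)\to\cA_\kappa(\OO)$. We can write $\Lambda=\Lambda_{\beta_0}+p\Lambda'$ with $\Lambda'$ of the same kind, and then repeat this for $\Lambda'$. We obtain $\Lambda=\Lambda_\beta$ with $\beta=\sum p^i\beta_i$.
\end{proof}

We now take $\lambda=0$ and $q\leq2$, so that the only condition on $p$ is $p\nmid6ND_L$. In these cases $H^q(\Gamma_N,\Q)$ is spanned by special cycles. For neat congruence subgroups this is the theorem of Bergeron, Li, Millson and Moeglin \cite[Section~1]{BLMM}, and the general case follows by transfer.

\begin{theorem}\label{generation}
Let $N$ be a multiple of $D_L$.
\begin{enumerate}
\item Let $V$ have signature $(n,1)$ with $n\geq8$. Every class in $H^1(\Gamma_N,\Z)$ becomes, on some $\Gamma_{N^a}$, a $\Z[1/6N]$-linear combination of the classes $Z(x)$. The unipotent elements of $\Gamma_N$ generate $H_1(\Gamma_N,\Z[1/6N])$ modulo torsion.
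\item Let $V$ have signature $(n,2)$ with $n\geq9$. Modulo torsion and rational multiples of the class of the Hodge bundle, every class in $H^2(\Gamma_N,\Z)$ becomes, on some $\Gamma_{N^a}$, a $\Z[1/6N]$-linear combination of the Heegner divisors $Z(x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\alpha$ be the given class. For some integer $c\geq1$, the class $c\alpha$ is an integral combination of special cycles. For every $p\nmid6N$ the module $H/\SC$ is torsion, so $H=\SC$ by Theorem \ref{main}. As $\OO$ is faithfully flat over $\Z_{(p)}$, the class $\alpha$ is a $\Z_{(p)}$-linear combination of special cycles at some level $N^a$, modulo torsion and $\Q\mathbf e$. We choose one $a$ which works for all $p\mid c$ with $p\nmid6N$. The class $\mathbf e$ is, up to sign, that of the Hodge bundle if $q=2$. If $q=1$, then $\mathbf e=0$ and $H^1$ is torsion free. This proves the statements on cohomology.

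Let $q=1$ and $p\nmid6N$. Suppose that a homomorphism $\alpha:\Gamma_N\to\Z$ is divisible by $p$ on all unipotent elements. Then $\alpha\in pH$ by Theorem \ref{main}(1). By transfer, $\alpha$ is divisible by $p$ on $\Gamma_N$. So the unipotent elements generate a subgroup of finite index prime to $p$ in $H_1(\Gamma_N,\Z)/\mathrm{torsion}$.
\end{proof}

\begin{theorem}\label{isomorphism}
Let $V$ have signature $(n,1)$ with $n\geq8$, let $L$ be split at every prime, and put $R=\Z[1/6D_L]$. Then the lift
\[
H_1(\Gamma_1,R)/\mathrm{torsion}\longrightarrow S_{(n+1)/2,\rho_L}(R)
\]
is an isomorphism, and the classes $Z(m,\mu)$ generate $H^1(\Gamma_1,R)$.
\end{theorem}

\begin{proof}
Let $p\nmid6D_L$, and apply Theorem \ref{main} with $N=1$. We get $\SC=H^1(\Gamma_1,\OO)$, whose dual is $H_1(\Gamma_1,\OO)/\mathrm{torsion}$. Put $\rho=\bigotimes_{\ell\in S}\rho_\ell$. By Proposition \ref{split}, restriction to $\rho$ gives
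\[
\Hom_{G'}(\cS_1,\cA)\cong\Hom_{\Mp_2(\Z_S)}(\rho,\cA),
\]
and the right hand side contains $S_{\kappa,\rho_L}(\OO)/p$. By Lemma \ref{span} and Theorem \ref{main}(2), the lift identifies $\Hom_\OO(\SC,\OO)/p$ with the left hand side. Hence
\[
H_1(\Gamma_1,\OO)/\mathrm{torsion}\longrightarrow S_{\kappa,\rho_L}(\OO)
\]
is a map of free $\OO$-modules of finite rank which is bijective modulo $p$. It is therefore bijective. As this holds for all $p\nmid6D_L$, the first assertion follows. The second follows because the Fourier coefficients generate the dual of $S_{\kappa,\rho_L}(R)$.
\end{proof}

We close by returning to singular theta lifts. By \cite[Theorem~3.1]{Bo99}, a Fourier polynomial with the appropriate symmetry in $\mu$ is the polar part of a weakly holomorphic form of weight $2-\kappa$ for $\overline\rho_L$ exactly when it annihilates all cusp forms of weight $\kappa$ for $\rho_L$. So Theorem \ref{isomorphism} yields a converse theorem modulo $p$.

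\begin{corollary}
Let $L$ be as in Theorem \ref{isomorphism}, and let $p\nmid6D_L$. Suppose that finitely many integers $c(m,\mu)=-c(m,-\mu)$ satisfy
\[
\sum_{m,\mu}c(m,\mu)Z(m,\mu)=0\quad\text{in }H^1(\Gamma_1,\F_p).
\]
Then there is a weakly holomorphic form of weight $(3-n)/2$ for $\overline\rho_L$ whose polar part has coefficients in $\Z[1/6D_L]$ and is congruent to $\sum c(m,\mu)e(-m\tau)\mathfrak e_\mu$ modulo $p$.
\end{corollary}

\begin{proof}
The sum is divisible by $p$ in $H^1(\Gamma_1,\Z)$. So it equals $p\sum c'(m,\mu)Z(m,\mu)$ with $c'(m,\mu)\in\Z[1/6D_L]$. Since $Z(m,-\mu)=-Z(m,\mu)$, we may take $c'$ odd in $\mu$. By Theorem \ref{isomorphism}, $c-pc'$ annihilates all cusp forms, and hence it is a polar part.
\end{proof}

\end{document}
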